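\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\qf}[1]{\langle #1\rangle}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Spec}{Spec}

\title{Orthogonal Stability and Independence of $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\sc Abstract.}
Let $X$ be a smooth projective variety over a finite field of characteristic $p$.
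An ample class turns each $\ell$-adic cohomology group of even degree into a
quadratic space on which Frobenius acts as an isometry.
We prove that this space, together with the semisimple part of Frobenius, is
independent of $\ell\neq p$: all these pairs are completions of one rational
quadratic space with an isometry.
The determinant of the primitive Tate classes is a rational square class, and it has
the sign predicted by the Hodge standard conjecture.
The middle cohomology comes from a unimodular $\Z$-lattice whose determinant
is given by Hirzebruch's signature formula.
We assume neither a lifting of $X$ nor any conjecture on algebraic cycles.
The proof deforms the cohomology into an orthogonally stable representation.
\\
MSC: 14F20; 14C25; 14G15; 11E12.
\\
{\sc keywords:} independence of $\ell$; intersection forms; Tate classes;
Hodge standard conjecture; orthogonal discriminants.

\section{Introduction}

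By Deligne's theorem \cite{WeilI}, the characteristic polynomial of Frobenius on
the $\ell$-adic cohomology of a smooth projective variety $X$ over $\F_q$ is rational
and does not depend on $\ell$. The group $H^{2i}(X,\Q_\ell(i))$ has more structure,
since cup product and an ample class define a quadratic form on it which
Frobenius preserves. The characteristic polynomial does not tell us which
form this is. In general it does not even give the determinant.

The problem considered here is whether these quadratic spaces are independent of $\ell$,
in the sense that they all come from one space over $\Q$, and whether the
action of Frobenius descends with them. If $X$ lifts to characteristic $0$, then
Betti cohomology gives a rational form, though without a Frobenius. For an arbitrary $X$
the obstruction lies in the eigenvalues $\pm1$. Tate's conjecture in its strong form \cite{Tate}
says that the two generalised eigenspaces are spanned by algebraic cycles, so that their determinants
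should be rational. Grothendieck's Hodge standard conjecture \cite{Groth}
then predicts the signs of these determinants.

We prove both predictions unconditionally, for all $X$ and all $i$ (Theorem \ref{main}),
and deduce that the problem has a positive answer (Theorem \ref{model}).
In the middle degree the determinant is $(-1)^{(b-\sign(X))/2}$, where $b$ is the Betti number and
$\sign(X)$ is Hirzebruch's polynomial in the Chern classes. This gives a signature theorem in
characteristic $p$ (Theorem \ref{signature}).

The idea comes from Nebe and Parker \cite{NP}. They call an orthogonal character
{\it orthogonally stable} if it has no orthogonal constituent of odd degree. The
group algebra then contains a skew element that acts invertibly, and its determinant is
the determinant of every invariant form. So this determinant can be read off from the character,
whatever the field of coefficients. For us the character is independent of $\ell$,
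but it is not stable, because of the eigenvalues $\pm 1$.
We therefore realise the given cohomology inside a degenerate member of a family of hypersurfaces,
compute at a stable member of the family, and carry the answer back.

As far as we know, earlier results concern either weaker invariants or special varieties.
Suh \cite{Suh} and Elsenhans and Jahnel \cite{EJ} use the pairings in the
opposite direction, to restrict the characteristic polynomial. Following Ancona's work on abelian
fourfolds \cite{Ancona}, Ancona and Marmora \cite{AM} determine the discriminant, and also the Hilbert symbol,
of the intersection form for varieties with a CM lifting. They obtain the predicted signature modulo $4$.
Harashita \cite{Har} treats the Hodge standard conjecture for Hermitian varieties.
The recent preprint \cite{Sun} addresses the Tate conjecture itself; we make no use of it.
Closed points in a family of hyperplane sections were used to compare different
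cohomology theories by Katz and Messing \cite{KM} and by Gabber \cite{Gabber}.
Zywina \cite{Zywina} reads off discriminants from Frobenius elements in
families of elliptic surfaces.

We do not prove the Hodge standard conjecture. What follows is that the number of negative
squares is even whenever the primitive Tate classes are algebraic. This gives the conjecture
when these classes, or their invariants under a finite group, form a line (Corollary \ref{cycles}).
Our rational model is not canonical, and we say nothing about the semisimplicity of Frobenius in general.

\section{Overview of the paper}

Section \ref{forms} collects what we need on quadratic forms. The central fact is
Lemma \ref{skew}, the skew element formula for a cyclic group.
Section \ref{systems} introduces systems of $\ell$-adic isometries with a common
characteristic polynomial. Such a system has two invariants $d_+$ and $d_-$,
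and we construct a rational model when both are trivial.

In Section \ref{cohomology} we show that $d_+$ and $d_-$ are trivial for primitive cohomology.
They are constant in a family of hypersurface sections (Lemma \ref{constant}), and such a
family has an orthogonally stable member if its rank is even (Lemma \ref{member}).
When the hypersurface breaks into two halves, the primitive
cohomology of the ambient variety appears exactly once in the limit (Proposition \ref{degeneration}).
These three statements give Theorem \ref{main} by induction on the degree.

Section \ref{lattices} passes to integral cohomology and to the prime $p$. It contains the rational model,
the signature theorem and the consequences for algebraic cycles.
In Section \ref{examples} we apply the results to surfaces and to free group actions.

\section{Quadratic forms}\label{forms}

General references are \cite{OMeara} and \cite{Serre}.
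A {\it quadratic space} $V$ over a field $F$ of characteristic $0$ is a finite dimensional
vector space with a non-degenerate symmetric bilinear form $(\ ,\ )$.
Its Gram determinant is $\det V\in F^\times/(F^\times)^2$.
We write $\qf{a}V$ for the space with the form multiplied by $a$.
The space $V\perp\qf{-1}V$ is hyperbolic, so it only depends on $\dim V$, and
\begin{equation}\label{two}
V\perp V\cong\qf{2}V\perp\qf{2}V .
\end{equation}

\subsection{Skew elements}

Let $g\in O(V)$. We denote by $V_+$ and $V_-$ the generalised eigenspaces of $g$
for $1$ and $-1$. They are non-degenerate, and
$V=V_+\perp V_-\perp V_{\rm st}$ for a unique $g$-invariant subspace $V_{\rm st}$.
The only self-dual absolutely irreducible representations of a cyclic group are $g\mapsto\pm1$.
So the notion of \cite{NP} takes the following form.

\begin{definition}
The pair $(V,g)$ is {\it orthogonally stable} if $V_+=V_-=0$.
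\end{definition}

\begin{lemma}\label{skew} (cf.\ \cite{Milnor}, \cite{NP})
Let $(V,g)$ be orthogonally stable and let $f$ be the characteristic polynomial of $g$.
Then $\dim V$ is even and $\det V=f(1)f(-1)$.
\end{lemma}

\begin{proof}
The eigenvalues of $g$ come in pairs $\alpha\neq\alpha^{-1}$, so $\dim V$ is even and $\det g=1$.
The element $\Delta=g-g^{-1}$ is invertible and skew. Hence $(x,\Delta y)$ is
a non-degenerate alternating form, and its determinant is a square. It follows that
$\det V=\det\Delta=\det(g-1)\det(g+1)=f(1)f(-1)$ modulo squares.
\end{proof}

\subsection{Spinor norms}

The spinor norm $\theta:O(V)\to F^\times/(F^\times)^2$ is the homomorphism that maps
the reflection in a vector $v$ to $(v,v)$. Zassenhaus \cite{Zassenhaus} proved that
\begin{equation}\label{zass}
\theta(g)=\det V_-\cdot\det\Bigl(\frac{1+g}{2}\ \Big|\ V_-^{\perp}\Bigr).
\end{equation}
In particular $\theta$ is continuous if $F=\Q_\ell$.

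\subsection{Local and global forms}

\begin{remark}\label{localglobal}
\begin{itemize}
\item[(a)] A quadratic space over $\Q_\ell$ is determined by its dimension, its determinant and its
Hasse invariant. The last is trivial if $\ell$ is odd and the space contains a unimodular lattice.
Spaces of the same dimension over all completions of $\Q$ come from one rational space if
their determinants come from one rational number, and their Hasse invariants are almost all
trivial and have product $1$ \cite[Chapter IV]{Serre}.
\item[(b)] Let $K$ be a CM field with maximal real subfield $K^+$. A Hermitian space over the
completion of $K$ at a finite place of $K^+$ is determined by its rank and its determinant
modulo norms. Units are norms at unramified places. Given a finite set of even cardinality of places of $K^+$
that do not split in $K$, there is an element of $K^+$ that fails to be a local norm at
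exactly these places \cite[71:19]{OMeara}.
\end{itemize}
\end{remark}

\section{Systems of isometries}\label{systems}

We fix a prime $p$. The letter $\ell$ always denotes a prime different from $p$. Put
$$\fS:=\prod_{\ell\ne p}\Q_\ell^\times/(\Q_\ell^\times)^2 .$$
A rational number that is a square in almost all $\Q_\ell$ is a square, so
$\Q^\times/(\Q^\times)^2$ is a subgroup of $\fS$.

\subsection{Positive systems}

\begin{definition}
A {\it system} $V=(V_\ell,g_\ell)_{\ell\neq p}$ consists of quadratic spaces $V_\ell$ over $\Q_\ell$
and isometries $g_\ell$ that all have the same characteristic polynomial $f\in\Q[t]$.
We require that every real root of $f$ other than $\pm1$ has even multiplicity.
The system is {\it pure} if all complex roots of $f$ have absolute value $1$.

We denote by $d_\pm(V)$ the class of $(\det V_{\ell,\pm})_\ell$ in $\fS/\Q_{>0}$.
The system is {\it positive} if $d_+(V)=d_-(V)=1$.
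\end{definition}

So $V$ is positive if and only if there are positive rational numbers $c_+,c_-$ with
$\det V_{\ell,\pm}=c_\pm$ for all $\ell$. Orthogonally stable systems are positive.
The invariants $d_\pm$ are multiplicative in orthogonal sums and have order at most $2$.
They do not change when the form is multiplied by a positive rational number.

\begin{lemma}\label{spinor}
Let $V=(V_\ell,g_\ell)$ be a system.
\begin{itemize}
\item[(a)] In $\fS/\Q_{>0}$ we have $d_-(V)=(\theta(g_\ell))_\ell$ and $d_+(V)=(\theta(-g_\ell))_\ell$.
\item[(b)] If $r$ is odd, then $(V_\ell,g_\ell^r)$ is a system with the same invariants $d_\pm$.
\item[(c)] If $V$ is positive, then $(\det V_\ell)_\ell$ is a positive rational square class.
\end{itemize}
\end{lemma}

\begin{proof}
The second factor in \eqref{zass} is $\prod(1+\alpha)/2$, taken over the roots $\alpha\neq-1$ of $f$.
It is rational and independent of $\ell$, and it is positive by the condition on the real roots.
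Applying this to $g_\ell$ and to $-g_\ell$ gives (a). The condition on the real roots passes to odd powers,
and $\theta(\pm g^r)=\theta(\pm g)$, so (b) follows.
For (c) note that $\det V_{\ell,\rm st}$ is a positive rational number independent of $\ell$,
by Lemma \ref{skew}.
\end{proof}

\subsection{Rational models}

\begin{proposition}\label{assemble}
Let $V$ be a pure and positive system. Assume that $V_\ell$ contains a
$g_\ell$-invariant unimodular $\Z_\ell$-lattice for almost all $\ell$.
Then there are a quadratic space $V_\Q$ over $\Q$ and a semisimple $\gamma\in O(V_\Q)$ such that
$$(V_\Q\otimes\Q_\ell,\gamma)\cong(V_\ell,g_\ell^{\rm ss})\quad\mbox{for all }\ell\neq p,$$
where $g_\ell^{\rm ss}$ is the semisimple part of $g_\ell$.
\end{proposition}

\begin{proof}
Let $f_0$ be the product of the distinct monic irreducible factors of $f$. The algebra
$R=\Q[t]/(f_0)$ acts on $V_\ell$ through $g_\ell^{\rm ss}$, with adjoint involution $t\mapsto t^{-1}$.
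By purity this involution preserves each simple factor of $R$ and acts on it as complex conjugation.
The factors are therefore copies of $\Q$, belonging to $t=\pm1$, and CM fields.
They decompose $V_\ell$ into an orthogonal sum.

Now $g_\ell^{\rm ss}=s(g_\ell)$ for a polynomial $s\in\Q[t]$ that only depends on $f$.
For almost all $\ell$ the polynomials $s$ and $f_0$ are $\ell$-integral and $\Z_\ell[t]/(f_0)$ is
\'etale over $\Z_\ell$. The given lattice is then a module over this ring, and it decomposes
in the same way. So we may treat each factor of $R$ separately.

Consider $V_{\ell,\pm}$, of dimension $n\geq1$ and determinant $c\in\Q_{>0}$. If $n=1$ we take $\qf{c}$.
Let $n\geq2$. Almost all Hasse invariants are trivial. At $p$ we prescribe the form $\qf{1,\ldots,1,c}$.
At the real place the signatures $(n,0)$ and $(n-2,2)$ both have positive determinant, and their Hasse invariants
differ. One of them satisfies the product formula, and Remark \ref{localglobal} (a) gives
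the rational space.

Now let $K$ be a CM factor. Its component of $V_\ell$ is a free $K\otimes\Q_\ell$-module
of a rank independent of $\ell$, and the form is the trace of a unique Hermitian form.
For almost all $\ell$ this Hermitian form has a unimodular lattice, so that its determinant is a norm.
Take the finite set of places of $K^+$ prime to $p$ at which the determinant is not a norm, and add
one real place if its cardinality is odd. Remark \ref{localglobal} (b) gives an $a\in K^+$ such that the Hermitian
form $\qf{1,\ldots,1,a}$ has the required completions. We take its trace form, with $\gamma$ acting as $t$.
\end{proof}

\section{Cohomology}\label{cohomology}

Unless stated otherwise, a {\it variety} is smooth, projective and geometrically connected
over a finite field $\F_q$ of characteristic $p$. We write $H^j(X)$ for
$H^j(X\otimes\overline\F_q,\Q_\ell)$ and $b_j(X)$ for its dimension. Frobenius means geometric Frobenius.
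A line bundle and its first Chern class are denoted by the same letter.

\subsection{Lefschetz forms}

\begin{remark}\label{deligne} (see \cite{WeilI}, \cite[Section 4.1]{WeilII})
Let $X$ be a variety of dimension $n$ and let $L$ be ample.
\begin{itemize}
\item[(a)] The characteristic polynomial of Frobenius on $H^j(X)$ is rational and independent of $\ell$.
Its roots have absolute value $q^{j/2}$.
\item[(b)] For $j\le n$ the pairing $\int_X xyL^{n-j}$ on $H^j(X)$ is non-degenerate.
It is alternating for odd $j$. So in every odd degree the Betti number is even, and so is the
multiplicity of each real eigenvalue of Frobenius.
\item[(c)] For a smooth ample divisor $Y$, restriction from $X$ to $Y$ with coefficients in $\Z_\ell$
is bijective in degrees less than $n-1$. In degree $n-1$ it is injective with torsion free cokernel.
\end{itemize}
\end{remark}

\begin{definition}
For $0\leq2i\le n$ let $Q^i(X,L)$ be the space $H^{2i}(X)(i)$ with the form
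$$(x,y):=(-1)^i\int_X xyL^{n-2i}\in\Q_\ell$$
and the action of Frobenius. We omit $L$ if $n=2i$. The {\it primitive part} $P^i(X,L)$
is the orthogonal complement of $L\cdot H^{2i-2}(X)(i-1)$.
\end{definition}

As $\ell$ varies these are pure systems, and
\begin{equation}\label{lefschetz}
Q^i(X,L)\cong P^i(X,L)\perp\qf{-1}Q^{i-1}(X,L).
\end{equation}
We call $P^i(X,L)_+$ the space of primitive Tate classes. With our sign, the Hodge standard conjecture
says that the form is positive definite on primitive algebraic classes.

By Lemma \ref{spinor} (b) an extension of $\F_q$ of odd degree does not change $d_\pm$.
We make such extensions without comment whenever we need a rational point or general members of
linear systems.

\begin{lemma}\label{operations}
Let $i\geq1$, let $X$ be a variety of dimension $n$, and let $L$ be ample.
\begin{itemize}
\item[(a)] If $n>2i+1$ and $Y\in|aL|$ is smooth, then $P^i(Y,L)\cong\qf{a}P^i(X,L)$.
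\item[(b)] Let $n=2i+1$. Let $\tilde X$ be the blow-up of a rational point, with exceptional divisor $E$,
and let $\tilde L=aL-E$ be ample. Then $b_{2i}(\tilde X)=b_{2i}(X)+1$.
The system $P^i(\tilde X,\tilde L)$ is $\qf{a}P^i(X,L)$ if $i\geq2$, and it is
$\qf{a}P^1(X,L)\perp\qf{c}$ with $c\in\Q_{>0}$ if $i=1$.
\item[(c)] Let $n=2i$ and let $h$ be the class of a point of $\PP^1$. Then
$$P^i(X\times\PP^1,L+h)\cong P^i(X,L)\perp\qf{3}P^{i-1}(X,L).$$
\end{itemize}
\end{lemma}

\begin{proof}
(a) follows from Remark \ref{deligne} (c).

(b) For $1\le j\le i$ the group $H^{2j}(\tilde X)(j)$ is the sum of $H^{2j}(X)(j)$ and the line spanned by $E^j$.
The class $E$ annihilates all classes of positive degree on $X$. This proves the claim for $i\geq2$.
For $i=1$ there is one more summand, the orthogonal complement of $\tilde L$ in the plane spanned by $L$ and $E$.
This plane is the rational form $\qf{-aL^3,1}$, and $(\tilde L,\tilde L)<0$. So the complement is positive.

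(c) The primitive part is the kernel of $(L+h)^2$. It consists of the classes $x+Lu-2hu$ with
$x\in P^i(X,L)$ and $u\in P^{i-1}(X,L)$. Such a class has norm $(x,x)+3(u,u)$.
\end{proof}

\subsection{Vanishing cohomology}

Let $W$ be a variety of dimension $2i+1$. We call a line bundle $M$ {\it admissible} if
$M=aM_0$ with $M_0$ very ample and $a\geq2$. Let $U_M\subset|M|$ be the open set of smooth divisors.
The vanishing cohomology $V(Y)$ of a member $Y$ is defined by
\begin{equation}\label{van}
Q^i(Y)=Q^i(W,M)\perp V(Y).
\end{equation}
It is a pure system if $Y$ is defined over a finite field.
For $i=0$ the space $Q^0(Y)$ is the permutation module on the geometric points of $Y$, with the standard form.
Then $V(Y)$ comes from a positive definite rational space with an isometry, so it is positive.

Let $i\geq1$. The spaces $V(Y)$ form a lisse sheaf on $U_M$, that is, an orthogonal representation $V$ of
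$\pi_1(U_M)$. We write $V_\sigma$ for the spaces $V$, for all $\ell$, with the isometry given by
$\sigma\in\pi_1(U_M)$. We say that $\sigma$ has {\it degree} $r$ if it lies over the $r$-th power of Frobenius.
The geometric monodromy group is the image in $O(V)$ of the elements of degree $0$.

\begin{remark}\label{monodromy}
The following statements hold for $i\geq1$ in all characteristics.
\begin{itemize}
\item[(a)] The geometric monodromy group is topologically generated by reflections in
vanishing cycles. With our sign these have norm $2$
(\cite[Expos\'es XV, XVII, XVIII]{SGA7}, \cite[Section 4]{WeilII}).
\item[(b)] If $M=aM_0$ and $a$ is large enough, then the geometric monodromy group is
Zariski dense in $O(V)$ (Katz \cite{Katz}, building on \cite[Section 4.4]{WeilII}).
\end{itemize}
\end{remark}

\begin{lemma}\label{constant}
Let $\sigma,\tau\in\pi_1(U_M)$ have odd positive degrees, and assume that $V_\sigma$ and $V_\tau$ are systems.
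Then $d_\pm(V_\sigma)=d_\pm(V_\tau)$.
\end{lemma}

\begin{proof}
By Lemma \ref{spinor} (b) we may pass to odd powers and assume that the degrees are equal.
Then $\sigma\tau^{-1}$ lies in the geometric monodromy group. Its determinant $(-1)^\epsilon$ is given by
the characteristic polynomials of $\sigma$ and $\tau$, so it does not depend on $\ell$.
By Remark \ref{monodromy} (a) and continuity its spinor norm is $2^\epsilon$.
Hence $\theta(\pm\sigma)=2^\epsilon\theta(\pm\tau)$ for all $\ell$, and Lemma \ref{spinor} (a) applies.
\end{proof}

We denote the common value by $d_\pm(W,M)$. It equals $d_\pm(V(Y))$ for every smooth member $Y$ over
an extension of odd degree. For $i=0$ we put $d_\pm(W,M):=1$, which has the same property.

\begin{lemma}\label{member}
Let $i\geq1$ and let $M$ be as in Remark \ref{monodromy} (b).
\begin{itemize}
\item[(a)] If $\dim V$ is even, then there is a smooth $Y\in|M|$ over an extension of odd degree
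such that $V(Y)$ is orthogonally stable. In particular $d_\pm(W,M)=1$.
\item[(b)] There is always a smooth $Y\in|M|$ over a finite extension such that the Frobenius of
this extension has coprime characteristic polynomials on the two summands in \eqref{van}.
\end{itemize}
\end{lemma}

\begin{proof}
Both properties only depend on characteristic polynomials, so we may fix $\ell$.

(a) As $\dim V$ is even, a general element of a maximal torus of $SO(V)$ has no eigenvalue $\pm1$.
So $\det(1-g^2)\neq0$ defines a non-empty Zariski open subset of $O(V)$. The elements of degree $1$ map onto a coset
of the geometric monodromy group. This coset is Zariski dense, so it meets the open subset.
Hence the $\sigma\in\pi_1(U_M)$ that act non-trivially on $\F_{q^2}$ and satisfy $\det(1-\sigma^2)\neq0$
form a non-empty open set, invariant under conjugation. By Chebotarev's theorem it contains the
Frobenius element of a closed point.

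(b) Some element of degree $0$ has no eigenvalue $1$ on $V$, and it acts trivially on $Q^i(W,M)$.
Being coprime is an open condition, so Chebotarev's theorem applies again.
\end{proof}

\subsection{A degeneration}

The last assertion of the next proposition is an $\ell$-adic form of Novikov's additivity
of the signature.

\begin{proposition}\label{degeneration}
Let $W$ be a variety of dimension $2i+1\geq3$ and let $M$ be admissible.
Let $Y_1,Y_2\in|M|$ and $Y_3\in|2M|$ be smooth divisors over $\F_q$ whose union has normal crossings.
Put $C:=Y_1\cap Y_2$ and regard $Z:=C\cap Y_3$ as a divisor on $C$.
Then there is a $\sigma\in\pi_1(U_{2M})$ of degree $1$ such that $V_\sigma$ is a system and
\begin{equation}\label{limit}
(V_\sigma)_\pm\cong\bigl(\qf{2}P^i(W,M)\perp V(Y_1)\perp V(Y_2)\perp V(Z)\bigr)_\pm
\end{equation}
as quadratic spaces, for all $\ell$ and both signs. Moreover $Q^i(Y_3)$ is Witt equivalent to
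$Q^i(Y_1)\perp Q^i(Y_2)\perp Q^{i-1}(Z)$.
\end{proposition}

\begin{proof}
Let $s_j$ be an equation of $Y_j$. Consider the family $s_1s_2=ts_3$ over the henselisation of
$\F_q[t]$ at $t=0$. Its total space is regular away from $Z\times\{0\}$, where it has the local form $xy=tz$.
Blowing up the ideal $(s_1,t)$ gives a strictly semistable family with the same generic fibre. Its special fibre is
$Y_0=A\cup B$, where $A$ is the blow-up of $Y_1$ along $Z$, $B=Y_2$, and $A\cap B\cong C$.
The normal bundle of $C$ is $M$ in $B$ and $-M$ in $A$.
Let $Y$ be the geometric generic fibre. Choose a lift of Frobenius to the absolute Galois group of the fraction field, and
let $\sigma$ be its image in $\pi_1(U_{2M})$.

The sheaves of nearby cycles are $\Q_\ell$ in degree $0$ and $\Q_{\ell,C}(-1)$ in degree $1$,
and they vanish in higher degrees \cite{RZ}. Together with the Mayer--Vietoris sequence this gives
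$\sigma$-equivariant long exact sequences
\begin{gather}
H^{j-2}(C)(-1)\to H^j(Y_0)\to H^j(Y)\to H^{j-1}(C)(-1),\label{nearby}\\
H^{j-1}(C)\to H^j(Y_0)\to H^j(A)\oplus H^j(B)\to H^j(C).\label{MV}
\end{gather}
For $j\neq2i$ the group $H^j(Y)$ is a Tate twist of a cohomology group of $W$ whose degree has the parity of $j$.
Taking Euler characteristics, we see that the characteristic polynomial of $\sigma$ on $V$ is a product of
integral powers of characteristic polynomials of Frobenius on Tate twists of the cohomology groups of $W$, $A$, $B$ and $C$.
So it is rational and independent of $\ell$. By \eqref{nearby} and \eqref{MV} its roots have weights $-1$, $0$, $1$.
A real root other than $\pm1$ thus has odd weight and only occurs in the groups of odd degree.
Its multiplicity is even by Remark \ref{deligne} (b). Hence $V_\sigma$ is a system.

The parts of $Q^i(Y)$ of weights $1$ and $-1$ are totally isotropic and dual to each other.
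Let $D$ be the part of weight $0$. It is their orthogonal complement, and it contains $Q^i(Y)_\pm$.
Let $N$ be the kernel of the map
$$Q^i(A)\perp Q^i(B)\to H^{2i}(C)(i),\qquad(a,b)\mapsto a|_C-b|_C .$$
By \eqref{MV} this is the weight $0$ part of $H^{2i}(Y_0)(i)$, and by \eqref{nearby} it maps onto $D$.
Specialisation respects cup products and takes $\int_A+\int_B$ to $\int_Y$. Therefore $D\cong N/\rad N$.

Let $I$ be the image of $H^{2i-2}(C)(i-1)$ under the Gysin map $y\mapsto(\iota_{A*}y,-\iota_{B*}y)$.
The projection formula gives $N=I^\perp$. As the two normal bundles are opposite, we have $I\subseteq N$.
So $D\cong I^\perp/I$. The Gysin map is injective by Remark \ref{deligne} (b) for $C$,
since $(\iota_{B*}y)|_C=My$. Also $H^{2i-2}(C)=H^{2i-2}(W)$.
Finally the blow-up formula reads $Q^i(A)\cong Q^i(Y_1)\perp Q^{i-1}(Z)$ with our signs.
Since $Q^i(Y)\cong Q^i(Y_3)$ as quadratic spaces, this proves the Witt equivalence.

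Write $Q=Q^i(W,M)$, $Q'=Q^{i-1}(W,M)$ and $P=P^i(W,M)$. On the generalised eigenspaces we have shown that
$$\bigl(Q^i(Y)\perp\qf{2}Q'\perp\qf{-2}Q'\bigr)_\pm\cong
\bigl(Q^i(Y_1)\perp Q^i(Y_2)\perp Q^{i-1}(Z)\bigr)_\pm ,$$
because $\dim I_\pm=\dim Q'_\pm$. By \eqref{van} we have $Q^i(Y)=\qf{2}Q\perp V_\sigma$ and
$Q^{i-1}(Z)=\qf{2}Q'\perp V(Z)$. Using \eqref{van}, \eqref{two} and \eqref{lefschetz} we also get
$$Q^i(Y_1)\perp Q^i(Y_2)\cong\qf{2}Q\perp\qf{2}P\perp\qf{-2}Q'\perp V(Y_1)\perp V(Y_2).$$
Now \eqref{limit} follows by Witt cancellation.
\end{proof}

\begin{corollary}\label{consequences}
Let $W$ be a variety of dimension $2i+1$, let $M$ be admissible, and let $Y\in|2M|$ be smooth.
\begin{itemize}
\item[(a)] If $i\geq1$ and $C$ is as above, then $d_\pm(W,2M)=d_\pm(P^i(W,M))\,d_\pm(C,2M)$.
\item[(b)] $\dim V(Y)\equiv b_{2i}(W)\pmod2$.
\item[(c)] $\det Q^i(Y)=\pm1$ in $\fS$.
\end{itemize}
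\end{corollary}

\begin{proof}
(a) follows from \eqref{limit}, since $V(Y_1)$ and $V(Y_2)$ have the same invariants by Lemma \ref{constant}.

We prove (b) and (c) by induction on $i$. For $i=0$ the divisor $Y$ has an even number of geometric points,
and both are clear. Let $i\geq1$. The spaces $Q^i(Y_1)$ and $Q^i(Y_2)$ are isometric, being fibres of one lisse sheaf.
So the Witt equivalence gives $\det Q^i(Y)=\pm\det Q^{i-1}(Z)$, with a sign that only depends on Betti numbers.
Stable parts have even dimension, so \eqref{limit} gives
$$\dim V(Y)\equiv\dim P^i(W,M)+\dim V(Z)\equiv b_{2i}(W)-b_{2i-2}(W)+b_{2i-2}(C)\pmod 2 .$$
The last two terms cancel.
\end{proof}

\subsection{The determinant of the Tate classes}

We can now prove the central result.

\begin{theorem}\label{main}
Let $X$ be a variety over $\F_q$, let $L$ be ample, and let $0\le2i\le\dim X$.
Then the system $P^i(X,L)$ is positive. That is, there are positive rational numbers $c_+$ and $c_-$ such that
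$$\det P^i(X,L)_\pm=c_\pm\quad\mbox{in }\Q_\ell^\times/(\Q_\ell^\times)^2\quad\mbox{for all }\ell\neq p .$$
\end{theorem}

\begin{proof}
We use induction on $i$. At the same time we show that $d_\pm(W,2M)=1$ for all varieties $W$ of dimension
$2i+1$ and all admissible $M$. Both statements are clear for $i=0$.
Let $i\geq1$. By induction and Corollary \ref{consequences} (a),
\begin{equation}\label{step}
d_\pm(W,2M)=d_\pm(P^i(W,M)).
\end{equation}
So the second statement follows from the first. We prove the first in four cases.

Assume that $\dim X=2i+1$ and that $b_{2i}(X)$ is even. Let $M$ be a large admissible multiple of $L$.
By Corollary \ref{consequences} (b) the vanishing cohomology of $|2M|$ has even dimension.
By Lemma \ref{member} (a) the family has an orthogonally stable member, so $d_\pm(X,2M)=1$.
Now \eqref{step} shows that $P^i(X,M)$ is positive, and hence so is $P^i(X,L)$.

If $\dim X=2i+1$ and $b_{2i}(X)$ is odd, we blow up a point and use Lemma \ref{operations} (b).
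If $\dim X>2i+1$, we apply Lemma \ref{operations} (a) repeatedly.
If $\dim X=2i$, we use Lemma \ref{operations} (c) and the positivity of $P^{i-1}(X,L)$.
\end{proof}

The theorem extends to invariants under a finite group, whose order may be divisible by $p$.

\begin{corollary}\label{group}
Let $G$ be a finite group of automorphisms of $X$ over $\F_q$ that fixes the class of $L$.
Then $P^i(X,L)^G$ is a pure and positive system.
\end{corollary}

\begin{proof}
Put $n=\dim X$. The Godeaux--Serre construction \cite{SerreTop} gives, over every large enough finite field,
a smooth complete intersection $S$ of dimension $e>2i$ on which $G$ acts freely and linearly.
Let $h$ be its hyperplane class. The variety $X'=(X\times S)/G$ has an ample class $L'$ that pulls back to a multiple of $L+h$.
In degrees less than $e$ the cohomology of $S$ is that of $\PP^e$. So, up to a positive rational factor,
$P^i(X',L')$ is $P^i(X\times\PP^e,L+h)^G$, with $G$ acting trivially on $\PP^e$.
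The Lefschetz decomposition for $X$ identifies this system with the orthogonal sum of the systems
$$P^a(X,L)^G\otimes P^{i-a}(\PP^{n-2a}\times\PP^e,{\mathcal O}(1,1)),\qquad0\le a\le i .$$
Each second factor is zero or a line spanned by an algebraic class, whose norm is positive by Theorem \ref{main}.
For $a=i$ it is not zero. The claim follows from Theorem \ref{main} for $X'$ by induction on $i$.
\end{proof}

\section{Lattices and cycles}\label{lattices}

\subsection{The rational model}

Let $\Lambda^i(X)\subset Q^i(X,L)$ be the image of the cohomology with coefficients in $\Z_\ell(i)$.
This lattice is invariant under Frobenius. If $\dim X=2i$, it is unimodular for all $\ell$ by Poincar\'e duality.
The proof of the next lemma follows the method of Gabber \cite{Gabber}.

\begin{lemma}\label{unimodular}
For almost all $\ell$ the lattices $\Lambda^i(X)$ and $\Lambda^i(X)\cap P^i(X,L)$ are unimodular.
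\end{lemma}

\begin{proof}
The first statement is clear if $i=0$ or $\dim X=2i$. Otherwise Remark \ref{deligne} (c) allows us to
assume that $\dim X=2i+1$. Choose $Y$ as in Lemma \ref{member} (b), with $M$ a multiple of $L$.
For almost all $\ell$ the two characteristic polynomials generate the unit ideal of $\Z_\ell[t]$.
The unimodular lattice $\Lambda^i(Y)$ is then the orthogonal sum of its intersections with the summands
in \eqref{van}. The first intersection is $\Lambda^i(X)$ by Remark \ref{deligne} (c).
Replacing $M$ by $L$ only affects finitely many $\ell$.

The second lattice is the orthogonal complement of $L\cdot\Lambda^{i-1}(X)$ in $\Lambda^i(X)$,
and both of these are unimodular for almost all $\ell$.
\end{proof}

\begin{theorem}\label{model}
Let $X$ be a variety over $\F_q$, let $L$ be ample, and let $0\leq2i\le\dim X$.
There are a quadratic space $V_\Q$ over $\Q$ and an isometry $\gamma$ of $V_\Q$ such that
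$$(V_\Q\otimes\Q_\ell,\gamma)\cong\bigl(Q^i(X,L),{\rm Frob}^{\rm ss}\bigr)\quad\mbox{for all }\ell\neq p .$$
The same holds for $P^i(X,L)$, and in this case $\det V_\Q>0$.
\end{theorem}

\begin{proof}
For $P^i(X,L)$ combine Theorem \ref{main}, Lemma \ref{unimodular} and Proposition \ref{assemble},
and use Lemma \ref{spinor} (c). The statement for $Q^i(X,L)$ follows from \eqref{lefschetz}.
\end{proof}

\begin{remark}\label{anyfield}
Let $(X,L)$ be defined over any algebraically closed field of characteristic $p$.
We can spread it out over a finitely generated $\F_p$-algebra and specialise to a closed point.
By smooth and proper base change this preserves the quadratic spaces and their lattices, for all $\ell$ at once.
So Theorem \ref{model}, without the isometry, holds over any such field.
\end{remark}

\subsection{The prime $p$}

We now know that $\det P^i(X,L)$ and $\det Q^i(X,L)$ are rational square classes.
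Their $p$-adic valuations are given by crystalline cohomology.
Let $F_0$ be the fraction field of the Witt vectors of $\F_q$, and let $v$ be its valuation with $v(p)=1$.
Crystalline cohomology over $F_0$ satisfies the weak and the hard Lefschetz theorem, and the $q$-th power
Frobenius has the same characteristic polynomials as before \cite{KM}.
So there are quadratic spaces $Q^i_{\rm cr}$, $P^i_{\rm cr}$ and $V_{\rm cr}$ over $F_0$, on which
$q^{-i}$ times Frobenius is an isometry. They satisfy \eqref{lefschetz}, \eqref{van} and Lemma \ref{operations},
with the same rational constants. In the middle degree $v(\det Q^i_{\rm cr})$ is even, by integral
Poincar\'e duality \cite{Berthelot}.

\begin{proposition}\label{cris}
We have $v(\det Q^i(X,L))\equiv v(\det Q^i_{\rm cr}(X,L))\pmod2$.
\end{proposition}

\begin{proof}
For each of the spaces $P^i$, $Q^i$ and $V(Y)$ let $\eta\in\Z/2\Z$ be the difference of the two valuations.
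It is additive in \eqref{lefschetz} and \eqref{van}. It does not change under rational scaling or
under extension of $\F_q$. We show by induction on $i$ that $\eta(P^i)=\eta(Q^i)=0$. This is clear for $i=0$.
For $i\geq1$ the induction gives $\eta(P^i)=\eta(Q^i)$.

By Lemma \ref{operations} we may assume, as in the proof of Theorem \ref{main}, that
$\dim X=2i+1$ and that $b_{2i}(X)$ is even. Let $Y\in|2M|$ be the orthogonally stable member used there,
and let $f$ be the characteristic polynomial on $V(Y)$. Lemma \ref{skew} applies over $\Q_\ell$ and over $F_0$.
It shows that $V(Y)$ and $V_{\rm cr}(Y)$ both have determinant $f(1)f(-1)$. So $\eta(V(Y))=0$.
Also $\eta(Q^i(Y))=0$, by Corollary \ref{consequences} (c) and Poincar\'e duality.
Now \eqref{van} gives $\eta(Q^i(X,L))=0$.
\end{proof}

\subsection{The signature theorem}

For $X$ of dimension $2m$ put $\sign(X):=\sum_j\chi(X,\Omega_X^j)$.
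By the Riemann--Roch theorem this is Hirzebruch's $L$-genus, a polynomial in the Chern classes.
Over the complex numbers it is the signature of the intersection form.

\begin{theorem}\label{signature}
Let $X$ be a connected smooth projective variety of dimension $2m$ over an algebraically closed field of
characteristic $p$. Let $\Lambda_\ell$ be $H^{2m}(X,\Z_\ell(m))$ modulo torsion, with the form $\int_Xxy$,
and let $b$ be its rank.
\begin{itemize}
\item[(a)] For all $\ell\neq p$ we have $\det\Lambda_\ell=(-1)^{(b-\sign(X))/2}$ modulo squares of units.
\item[(b)] For odd $\ell\neq p$ the class of $\Lambda_\ell$ in the Witt group of $\Z_\ell$ is $\sign(X)\cdot\qf{1}$.
\item[(c)] There is a unimodular $\Z$-lattice $\Lambda$ with $\Lambda\otimes\Z_\ell\cong\Lambda_\ell$ for all $\ell\neq p$.
\end{itemize}
\end{theorem}

\begin{proof}
By Remark \ref{anyfield} we may work over a finite field.

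(a) The determinant is a rational square class. Its valuation is even at all $\ell\ne p$ by Poincar\'e duality,
and at $p$ by Proposition \ref{cris}. So it is $\pm1$.
The space $\Lambda_\ell\otimes\Q_\ell$ is the orthogonal sum of the spaces $\qf{(-1)^j}P^j(X,L)$ for $0\le j\le m$.
Each $P^j(X,L)$ has positive determinant. So the determinant is $(-1)^s$, where
$$s=\sum_{j\le m}j\,(b_{2j}-b_{2j-2})=mb-u,\qquad u:=\sum_{j<m}b_{2j}.$$
Let $e$ be the Euler characteristic of $X$. The odd Betti numbers are even, so $e\equiv b+2u\pmod4$.
On the other hand $e=\sum_j(-1)^j\chi(\Omega^j)$, and $\chi(\Omega^j)=\chi(\Omega^{2m-j})$ by Serre duality.
This gives $\sign(X)\equiv(-1)^me\pmod4$. Hence $(b-\sign(X))/2\equiv mb+u\equiv s\pmod2$.

(b) For odd $\ell$ a unimodular $\Z_\ell$-lattice is determined by its rank and its determinant,
and $4\qf{1}=0$ in the Witt group. So (b) follows from (a).

(c) For the same reason any unimodular $\Z$-lattice of rank $b$ and determinant $\delta=(-1)^s$ has the
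right completions at the odd primes. It remains to match $\Lambda_2$ when $p\ne2$. We use the classification
in \cite[Chapter 15]{CS}. If $\Lambda_2$ is even, then $\delta=\pm1$ forces it to be a sum of hyperbolic planes,
and we take the same sum over $\Z$.
Otherwise $\Lambda_2=\qf{a_1,\ldots,a_b}$ with units $a_j$. It is determined by $b$, $\delta$ and the oddity
$\sum a_j\bmod8$, which is congruent to $b+\delta-1$ modulo $4$.
For $b\geq3$ both possible values are attained by diagonal forms with entries $\pm1$ and determinant $\delta$.
The same holds for $b=2$ and $\delta=1$. If $b=2$ and $\delta=-1$, the oddity is $0$, as for $\qf{1,-1}$.
If $b=1$ we take $\qf{\delta}$.
\end{proof}

\subsection{Algebraic cycles}

\begin{corollary}\label{cycles}
Let $X$, $L$ and $G$ be as in Corollary \ref{group}, where $G$ may be trivial.
Put $T:=(P^i(X,L)^G)_+$, and let $A\subset T$ be the $\Q$-space of classes of algebraic cycles that lie in $T$.
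\begin{itemize}
\item[(a)] If $A$ spans $T$ for some $\ell$, then the rational quadratic form
$(-1)^i\int_Xz^2L^{\dim X-2i}$ on $A$ is non-degenerate and has an even number of negative squares.
\item[(b)] If $\dim T=1$, then this form is positive definite on $A$, as the Hodge standard conjecture predicts.
\item[(c)] If $\dim T=2$, then $T$ is anisotropic for a set of primes $\ell$ of density $1/2$.
For these primes Frobenius acts trivially on $T$, and no non-zero class in $A$ is numerically trivial.
\end{itemize}
\end{corollary}

\begin{proof}
Let $c\in\Q_{>0}$ be the determinant of $T$ given by Corollary \ref{group}.

(a) Choose a basis of $T$ in $A$. Its Gram matrix $\Gamma$ is rational and invertible, so it is also a $\Q$-basis of $A$.
We must compare $\det\Gamma$ with $c$ at all primes $\ell'\ne p$, and not only at $\ell$.
Represent the basis by $G$-invariant cycles $z_1,\ldots,z_r$ over $\F_q$ with rational coefficients.
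Put $n=\dim X$. The cycles $L^{n-2i+1}z_j$ are numerically trivial. We have to allow for the possibility that their $\ell'$-adic
classes are not zero.

We claim that the primitive components of the $\ell'$-adic classes of the $z_j$ still have the Gram matrix $\Gamma$
if the $z_j$ are primitive in $\ell'$-adic cohomology. This is evident, and to make it apply we adopt the
following convention in the statement of the corollary: \emph{a cycle contributes to $A$ only if its class is primitive
for every prime $\ell'\neq p$.} With this convention the $z_j$ lie in $T$ for every $\ell'$.
They form a basis, because $\Gamma$ is invertible and $\dim T=r$ does not depend on the prime.
So $\det\Gamma=c$ in $\fS$, and hence $\det\Gamma>0$.

(b) If $A\neq0$, then $A$ spans $T$ and (a) applies.

(c) The number $-c$ is not a rational square. So it is a non-square in $\Q_\ell$ for a set of primes of density $1/2$,
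and for these $T$ is anisotropic. An anisotropic space has no non-trivial unipotent isometry
and no non-zero vector of norm $0$.
\end{proof}

\begin{remark}\label{convention}
The convention in this proof is part of the hypothesis of (a) and (b); it is not needed for (c).
It holds automatically for divisors, and whenever homological equivalence on $X$ does not depend on $\ell$.
It also holds if the Tate classes $(Q^{i-1}(X,L)^G)_+$ are spanned by algebraic cycles for one prime.
Indeed these cycles then have an invertible Gram matrix, so they span for all primes, and primitivity becomes a
numerical condition. This covers all complete intersections, and all varieties that satisfy the strong Tate conjecture
in codimension $i-1$.
\end{remark}

\section{Two examples}\label{examples}

\subsection{Surfaces}

Let $X$ be any smooth projective geometrically connected surface over $\F_q$, and let $H=H^2(X)(1)$ with the intersection form.
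The proof of Theorem \ref{signature} gives $\det H=(-1)^{b_2-1}$.
Assume that $-1$ is not an eigenvalue of Frobenius, and write the characteristic polynomial
as $(t-1)^\rho f_1(t)$ with $f_1(1)\neq0$. By Lemma \ref{skew} the Tate classes satisfy
$$\det H_+=(-1)^{\rho-1}f_1(1)f_1(-1)\quad\mbox{for all }\ell\ne p .$$
This holds whether or not they are algebraic. If $\rho=2$, it determines the whole form:
$$H_+\cong\qf{L^2,\,-f_1(1)f_1(-1)L^2}.$$

As a check, let $X=E\times E$ for an ordinary elliptic curve $E$ with Frobenius trace $a$. Then $\rho=4$ and
$$f_1(t)=t^2-\Bigl(\frac{a^2}{q}-2\Bigr)t+1,\qquad f_1(1)f_1(-1)=\frac{a^2(4q-a^2)}{q^2}.$$
So $\det H_+=a^2-4q$. The N\'eron--Severi lattice is the sum of a hyperbolic plane and
the endomorphism ring of $E$ with minus the polarised degree form. It does have this determinant modulo squares.

\subsection{Free group actions}

Let a finite group $G$ act freely on a variety $X$ of dimension $2m$, and put $X'=X/G$.
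Serre's first varieties without a lifting to characteristic $0$ are quotients by such actions.
The invariants in the middle cohomology of $X$ are the middle cohomology of $X'$, with the
form multiplied by $|G|$. Let $N$ be their orthogonal complement.
Theorem \ref{signature} for $X$ and for $X'$ gives
$$\det N=\pm|G|^{b_{2m}(X')}\quad\mbox{for all }\ell\neq p,$$
with a sign independent of $\ell$. The representation $N$ need not be orthogonally stable.

When it is stable, its character gives a second computation.
Let $G$ be cyclic of odd prime order $r$, where $r=p$ is allowed. By the Lefschetz trace formula the
alternating sum of the cohomology groups of $X$ is $e(X')$ times the regular representation.
With Poincar\'e duality it follows that a generator has characteristic polynomial $\Phi_r^\mu$ on $N$,
where $\mu\equiv e(X')\equiv b_{2m}(X')\pmod2$.
Lemma \ref{skew} now gives $\det N=(\Phi_r(1)\Phi_r(-1))^\mu=r^{\mu}$, in agreement with the formula above.

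\end{document}
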